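\documentclass[titlepage,11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage[T1]{fontenc}
\newcommand\blackslug{\hbox{\hskip 1pt \vrule width 4pt height 8pt depth 1.5pt
        \hskip 1pt}}
\newcommand\bbox{\hfill \quad \blackslug \bigbreak}
\def\LL{,\ldots,}
\def\cupcup{\cup\cdots\cup}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\Claim}[2]{\medskip\noindent(#1) {\em #2}\par\medskip\noindent}

\title{Quasi-polynomial bounds for chromatic number.\\ Excluding a tree of radius two or a path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Let $H$ be a tree of radius two. Scott and Seymour proved that a graph with no induced copy of $H$, and with no complete $d$-partite subgraph whose parts have size $t$, has chromatic number at most a polynomial in $t$. The degree of their polynomial is exponential in $d$, and the resulting bound in terms of the clique number $\omega$ is doubly exponential. We prove the bound $(dt)^{O(\log d)}$, and hence the bound $\omega^{O(\log \omega)}$. The same bounds hold when $H$ is any path, and more generally when each component of $H$ is a broom or a tree of radius at most two. For paths with at least seven vertices, the best previous bound was exponential in $\omega$.
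\end{abstract}

\section{Introduction}

Write $\chi(G)$ and $\omega(G)$ for the chromatic number and clique number of a graph $G$, and call $G$ {\em $H$-free} if it has no induced subgraph isomorphic to $H$. Gy\'arf\'as~\cite{gyarfas} and Sumner~\cite{sumner} proposed the following.
\begin{thm}\label{GS}
{\bf Conjecture: }If $H$ is a forest, then the chromatic number of an $H$-free graph is bounded by a function of its clique number.
\end{thm}
The polynomial form of the conjecture asks for much more:
\begin{thm}\label{polyGS}
{\bf Conjecture: }If $H$ is a forest, there exists $b$ such that $\chi(G)\le \omega(G)^b$ for all $H$-free graphs $G$.
\end{thm}

Two classical cases of \ref{GS} are trees of radius two, due to Kierstead and Penrice~\cite{kierstead}, and brooms, due to Gy\'arf\'as~\cite{gyarfas,perfect}. (A {\em broom} is a path with any number of leaves attached to one of its ends. In particular the $n$-vertex path $P_n$ is a broom.) In both cases the known bounds are far from polynomial.

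Let $K_d(t)$ be the complete $d$-partite graph with $t$ vertices in each part. The strongest result for general trees of radius two is that of Scott and Seymour~\cite{poly5}:
\begin{thm}\label{SS}
Let $H$ be a tree of radius two and let $d\ge 1$. There is a polynomial $f$ such that for all $t\ge 1$, every $H$-free graph with no $K_d(t)$ subgraph has chromatic number at most $f(t)$.
\end{thm}
Their polynomial has degree exponential in $d$, and the case $t=1$ gives a bound doubly exponential in $\omega(G)$. Polynomial bounds in $\omega(G)$ are known for some special trees of radius two, such as double stars~\cite{poly3}.

Nguyen, Scott and Seymour~\cite{poly8} proved the analogue of \ref{SS} for brooms, with degree linear in $d$. For short paths more is known. Scott, Seymour and Spirkl~\cite{poly4} gave the bound $\omega(G)^{\log \omega(G)}$ for $P_5$-free graphs with $\omega(G)\ge 3$, and Nguyen~\cite{nguyenP5} has since proved \ref{polyGS} for $P_5$. (Logarithms are to base two.) Huang, Zhou and Zhou~\cite{hzz} recently obtained a bound $\omega(G)^{O(\log \omega(G))}$ for $P_6$. For $P_n$ with $n\ge 7$, the best bound we know of is $3(n-3)^{\omega(G)+4}$, due to Oum~\cite{oum}.

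We will prove:
\begin{thm}\label{main}
Let $H$ be a forest in which every component is a broom or has radius at most two. There exists $b$ such that for all integers $d\ge 2$ and $t\ge 1$, every $H$-free graph $G$ with no $K_d(t)$ subgraph satisfies
$$\chi(G)\le (dt)^{b\log d}.$$
\end{thm}
So the polynomial in \ref{SS} can be chosen with degree $O(\log d)$. Taking $t=1$ and $d=\omega(G)+1$, we deduce:
\begin{thm}\label{cor}
For every forest $H$ as in \ref{main}, and in particular for every tree of radius two and every path, there exists $b$ such that $\chi(G)\le \omega(G)^{b\log\omega(G)}$ for all non-null $H$-free graphs $G$.
\end{thm}
In the terminology of~\cite{poly8}, all these forests are {\em near-Esperet}. We have not been able to remove the logarithm from the exponent, and so \ref{polyGS} remains open for trees of radius two and for paths. Removing it for trees of radius two would show that they all satisfy the Erd\H{o}s-Hajnal conjecture~\cite{EH}. That conjecture has just been proved for paths and some subdivided claws (see~\cite{nguyenEH}), but as far as we know it is open for the claw with each edge subdivided once.

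As in~\cite{poly4}, the aim is to lose only a polynomial factor each time the clique number, or here $d$, is halved. Section 2 sets this up and proves a lemma that drives both cases. For trees of radius two, section 3 passes to a subgraph in which all neighbourhoods have small chromatic number, and section 4 colours that subgraph. Section 5 deals with brooms, and section 6 completes the proof.

All graphs are finite and simple. For $X\subseteq V(G)$ we abbreviate $\chi(G[X])$ to $\chi(X)$, and call $X$ {\em connected} if $G[X]$ is. The set of neighbours of a vertex $v$ is $N(v)$, and $M(v)=V(G)\setminus (N(v)\cup\{v\})$. Since $v$ has no neighbour in $M(v)$,
$$\chi(X\setminus N(v))\le \max\left(1,\chi(X\cap M(v))\right).$$

\section{Tame graphs}

We use Ramsey's theorem in the following standard form.
\begin{thm}\label{ramsey}
If $k\ge 2$, $s\ge 1$ and $\omega(G)\le k$, then any $k^s$ vertices of $G$ include a stable set of size $s$.
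\end{thm}

Let $k\ge 2$ and $c\ge 1$ be integers. A {\em block} of $G$ is a set $K\subseteq V(G)$ with $1\le |K|\le k$, such that the set of vertices adjacent to every member of $K$ has chromatic number at most $c$. We call $G$ {\em $(k,c)$-tame} if $\omega(G)\le k$ and every $X\subseteq V(G)$ with $\chi(X)>c$ includes a block. This property passes to induced subgraphs, and is preserved when $k$ is increased. The example to have in mind is a graph with no $K_d(t)$ subgraph, where $k=dt$ and the blocks we use are copies of $K_{\lceil d/2\rceil}(t)$.

Call a forest $H$ {\em good} if there is an integer $a\ge 0$ such that $\chi(G)\le k^ac$ for all $k\ge 2$ and $c\ge 1$ and all $(k,c)$-tame $H$-free graphs $G$. It is enough to check this for $k\ge k_0$, where $k_0$ depends only on $H$, because $\max(k,k_0)\le k^{k_0}$. Induced subgraphs of good forests are good. Most of the paper is devoted to showing that the forests in \ref{main} are good.

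In a $(k,c)$-tame graph, for an integer $n\ge 0$, we say that $X$ is {\em $n$-large} if $\chi(X)>k^nc$, and {\em $n$-small} otherwise. We will use two facts without reference:
\begin{itemize}
\item a union of at most $k$ sets that are $n$-small is $(n+1)$-small;
\item deleting at most $k-1$ sets that are $n$-small from an $(n+1)$-large set leaves an $n$-large set.
\end{itemize}

The first lemma is a version of an observation used in~\cite{poly8}.
\begin{thm}\label{avoid}
Let $G$ be $(k,c)$-tame, let $n\ge 0$, and let $B$ be $(n+2)$-large. Then every block contains a vertex $v$ such that $B\cap M(v)$ is $n$-large. Consequently, the set of all vertices $v$ for which $B\cap M(v)$ is $n$-small is $0$-small.
\end{thm}
\Proof
If a block $K$ has no such vertex, then $B\setminus N(v)$ is $n$-small for each $v\in K$. The remaining vertices of $B$ are adjacent to all of $K$, and so $\chi(B)\le k^{n+1}c+c\le k^{n+2}c$, a contradiction. The second statement follows since every $0$-large set includes a block. This proves \ref{avoid}.~\bbox

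The next lemma provides a set in which almost every neighbour of a vertex $v$ leads out of the neighbourhood of $v$.
\begin{thm}\label{escape}
Let $G$ be $(k,c)$-tame, let $n\ge 0$, and let $X\subseteq V(G)$. There exists $X'\subseteq X$ with $\chi(X')\ge \chi(X)/k$, such that for each $v\in X'$ the set
$$\{u\in X'\cap N(v):\ X\cap N(u)\cap M(v)\text{ is $n$-small}\}$$
is $(n+1)$-small.
\end{thm}
\Proof
For $v\in X$, let $D(v)$ be the set of $u\in X\cap N(v)$ such that $X\cap N(u)\cap M(v)$ is $n$-small. Put $R_0=X$, and for $i\ge 0$ let $R_{i+1}$ be the set of $v\in R_i$ such that $D(v)\cap R_i$ is $(n+1)$-large.

Suppose that there exists $v_0\in R_k$. We will choose pairwise adjacent vertices $v_0\LL v_k$, with $v_i\in D(v_{i-1})\cap R_{k-i}$ for $i\ge 1$. Assume that $i<k$ and $v_0\LL v_i$ have been chosen. The sets
$$Z_h=(X\cap N(v_{h+1}))\setminus N(v_h)\qquad (0\le h<i)$$
are $n$-small, and $D(v_i)\cap R_{k-i-1}$ is $(n+1)$-large. So the latter contains a vertex $v_{i+1}$ that lies in none of the sets $Z_h$. It is adjacent to $v_i$; so it is adjacent to $v_{i-1}$, since it is not in $Z_{i-1}$; and in the same way it is adjacent to $v_{i-2}\LL v_0$. This completes the choice, and contradicts $\omega(G)\le k$.

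Hence $R_k=\emptyset$, and one of the sets $R_i\setminus R_{i+1}\;(0\le i<k)$ has chromatic number at least $\chi(X)/k$. We may take it for $X'$. This proves \ref{escape}.~\bbox

\section{Private neighbours}

For $s\ge 2$, let $H_s$ be the rooted tree whose root has $s$ children, each of which has $s$ children that are leaves. To show that trees of radius at most two are good, it suffices to treat the trees $H_s$. The following lemma will let us choose the children of the root one at a time.

\begin{thm}\label{onechild}
Let $G$ be $(k,c)$-tame, and let $m\ge 0$ and $n\ge 4$. Let $A,Y$ be disjoint sets of vertices, such that $A$ is $n$-large and $Y\cap N(u)$ is $(m+3)$-large for each $u\in A$. Then there exist $v\in A$ and an $(n-4)$-large set $A'\subseteq A\cap M(v)$, such that $Y\cap N(u)\cap M(v)$ is $m$-large for each $u\in A'$.
\end{thm}
\Proof
For $v\in A$, let $I(v)$ be the set of $u\in A$ such that $Y\cap N(u)\cap M(v)$ is $m$-small, and let $J(v)$ be the set of $u\in A$ for which it is $(m+1)$-small. For all $u,v,w\in A$,
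$$Y\cap N(u)\cap M(v)\subseteq \left(Y\cap N(u)\cap M(w)\right)\cup \left(Y\cap N(w)\cap M(v)\right).$$
Therefore $I(w)\subseteq J(v)$ whenever $w\in I(v)$.

\Claim{1}{There is a block $K\subseteq A$ such that $B=A\setminus \bigcup_{w\in K}I(w)$ is $(n-2)$-large.}
Let $A_0$ be the set of $v\in A$ such that $A\setminus J(v)$ is $(n-2)$-small. Suppose that $A_0$ includes a block. The sets $A\setminus J(v)$, for $v$ in this block, have an $(n-1)$-small union, so some $u\in A$ belongs to $J(v)$ for every $v$ in the block. This contradicts \ref{avoid} applied to $Y\cap N(u)$. Thus $A_0$ is $0$-small, and so $A\setminus A_0$ includes a block $K_0$.

If $I(v)$ is $0$-small for every $v\in K_0$, then the union of these sets is $1$-small, and we take $K=K_0$. Otherwise, for some $v\in K_0$ there is a block $K\subseteq I(v)$. Then $\bigcup_{w\in K}I(w)\subseteq J(v)$, and $A\setminus J(v)$ is $(n-2)$-large because $v\notin A_0$. This proves (1).

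\bigskip

By \ref{avoid}, there exists $v\in K$ such that $A'=B\cap M(v)$ is $(n-4)$-large. Since $A'$ is disjoint from $I(v)$, this proves \ref{onechild}.~\bbox

\begin{thm}\label{fewescape}
Let $k>s\ge 2$ and $n=2s^2+3s$, and let $G$ be $(k,c)$-tame and $H_s$-free. For each vertex $z$, the set $A$ of all $u\in N(z)$ such that $N(u)\cap M(z)$ is $n$-large is $5s$-small.
\end{thm}
\Proof
Suppose that $A$ is $5s$-large. For $i=0\LL s$ we will find distinct, pairwise nonadjacent $a_1\LL a_i\in A$ and a set $A_i\subseteq A$ with the following properties, where $Y_i=M(z)\cap M(a_1)\cap\cdots\cap M(a_i)$:
\begin{itemize}
\item $A_i$ is $5(s-i)$-large, and $A_i\subseteq M(a_j)$ for $1\le j\le i$;
\item $Y_i\cap N(u)$ is $(n-3i)$-large for each $u\in A_i$;
\item for $1\le j\le i$, the set $L_j^i$ of vertices in $M(z)$ whose unique neighbour in $\{a_1\LL a_i\}$ is $a_j$ is $(n-3i)$-large.
\end{itemize}
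Take $A_0=A$, and assume that the properties hold for some $i<s$. Delete from $A_i$ every vertex $v$ such that $L_j^i\cap M(v)$ is $(n-3i-2)$-small for some $j$. By \ref{avoid} we have deleted $i$ sets that are $0$-small, so what remains is $(5(s-i)-1)$-large. Apply \ref{onechild} to this set, with $Y=Y_i$ and $m=n-3i-3$, and call the resulting vertex and set $a_{i+1}$ and $A_{i+1}$. The first two properties hold for $i+1$. So does the third, because $L_j^{i+1}=L_j^i\cap M(a_{i+1})$ for $j\le i$, and $L_{i+1}^{i+1}=Y_i\cap N(a_{i+1})$.

The sets $L_j=L_j^s\;(1\le j\le s)$ are pairwise disjoint and $2s^2$-large. We now choose $s$ vertices from each of them, one vertex at a time, shrinking the sets as we go. Assume that $h<s^2$ vertices have been chosen, and all the current sets are $2(s^2-h)$-large. By \ref{avoid}, each current set contains a vertex $x$ such that $L_j\cap M(x)$ is $2(s^2-h-1)$-large for all $j$. Choose such a vertex $x$ in the desired set, and replace every $L_j$ by $L_j\cap M(x)$. The $s^2$ vertices chosen are distinct and pairwise nonadjacent, and together with $z,a_1\LL a_s$ they induce $H_s$, a contradiction. This proves \ref{fewescape}.~\bbox

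\begin{thm}\label{localize}
Let $k>s\ge 2$, and let $G$ be $(k,c)$-tame and $H_s$-free. There exists $X\subseteq V(G)$ with $\chi(X)\ge \chi(G)/k$, such that $X\cap N(v)$ is $(2s^2+3s+2)$-small for every $v\in X$.
\end{thm}
\Proof
Let $X$ be given by \ref{escape}, applied to $V(G)$ with $n=2s^2+3s$. For $v\in X$, it follows from \ref{fewescape} that $X\cap N(v)$ is the union of an $(n+1)$-small set and a $5s$-small set. Since $5s\le n+1$, this proves \ref{localize}.~\bbox

\section{Cores and templates}

It remains to colour an $H_s$-free graph whose neighbourhoods have small chromatic number. We will show:
\begin{thm}\label{local}
For every $s\ge 2$ there exists $a$ with the following property. Let $k\ge 2$ and $\ell\ge 1$ be integers, and let $G$ be $H_s$-free, with $\omega(G)\le k$ and $\chi(N(v))\le \ell$ for every vertex $v$. Then $\chi(G)\le k^a\ell$.
\end{thm}
The proof uses the template method of Kierstead and Penrice~\cite{kierstead}, and its later steps follow Scott and Seymour~\cite{poly5}. The difference is in the choice of cores. Those of~\cite{poly5} are complete multipartite, and are found by an induction that is responsible for the doubly exponential bound. Ours are sets of bounded size that are as dense as possible.

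Throughout this section $s,k,\ell,G$ are as in \ref{local}, and
$$r=k^s,\quad q=(s^2+1)r,\quad R=(k+1)q,\quad m=(s+1)R,\quad w=4m+2.$$
We need a theorem of Scott, Seymour and Spirkl~\cite{poly1}:
\begin{thm}\label{biclique}
For every forest $H$ there exists $\gamma$ such that for all $t\ge 2$, every $H$-free graph with no $K_{t,t}$ subgraph has chromatic number at most $t^\gamma$.
\end{thm}
We also use the standard fact that a digraph with all outdegrees at most $D$ is $(2D+1)$-colourable, since its underlying graph is $2D$-degenerate. Here is a first application.

\begin{thm}\label{select}
Let $p\ge 1$, and let $Q_i\;(i\in I)$ be pairwise disjoint subsets of $V(G)$, such that every vertex has neighbours in at most $p$ of them. Let $z$ be a vertex that neither belongs to nor has a neighbour in any $Q_i$. Suppose that for each $i\in I$, some neighbour $a_i$ of $z$ has at least $r$ neighbours in $Q_i$. Then $|I|<3(s+1)pr$.
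\end{thm}
\Proof
Suppose not. By \ref{ramsey}, choose a stable set $L_i\subseteq Q_i\cap N(a_i)$ of size $s$ for each $i\in I$. Make a digraph on $I$, with an edge from $i$ to $j\ne i$ if some vertex in $L_i\cup\{a_i\}$ has a neighbour in $Q_j$. Its outdegrees are at most $(s+1)p$, so it has a stable set $I'$ of size $r$. The vertices $a_i\;(i\in I')$ are distinct, since $a_i$ has a neighbour in $Q_i$ and the others do not. By \ref{ramsey}, $s$ of them are pairwise nonadjacent. These vertices, their sets $L_i$, and $z$ induce $H_s$, a contradiction. This proves \ref{select}.~\bbox

The {\em weight} of $C\subseteq V(G)$ is $|E(G[C])|-m|C|$. Let $\phi(G)$ be the largest weight of a set of at most $w$ vertices; it is an integer with $0\le \phi(G)\le w^2$. If $\phi(G)>0$, a {\em core} of $G$ is a set of at most $w$ vertices with weight $\phi(G)$.

\begin{thm}\label{core}
Let $C$ be a core of $G$. Every vertex of $C$ has at least $m$ neighbours in $C$. If $v\notin C$, then all but at most $kq$ of the vertices in $C\cap N(v)$ have at least $q$ neighbours in $C\cap M(v)$.
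\end{thm}
\Proof
The first statement holds because deleting a vertex from $C$ does not increase its weight. For the second, let $B=C\cap N(v)$ and $a\in B$. Replacing $a$ by $v$ does not increase the weight either, so $|B\setminus\{a\}|\le |C\cap N(a)|$. Subtracting $|B\cap N(a)|$ from both sides gives
$$|B\cap M(a)|\le |C\cap N(a)\cap M(v)|.$$
Thus if $a$ has fewer than $q$ neighbours in $C\cap M(v)$, then $|B\setminus N(a)|\le q$. If there were more than $kq$ such vertices $a$, we could greedily choose a clique of $k+1$ of them. This proves \ref{core}.~\bbox

\begin{thm}\label{templates}
There is a polynomial $f$, depending only on $s$, such that if $\phi(G)>0$ then some $U\subseteq V(G)$ satisfies $\chi(U)\le f(k)\ell$ and $\phi(G\setminus U)<\phi(G)$.
\end{thm}
\Proof
Choose pairs $(C_1,P_1),(C_2,P_2),\ldots$, which we call {\em templates}, as follows. If $V(G)\setminus (P_1\cupcup P_{i-1})$ includes a core of $G$, let $C_i$ be one, and let $P_i$ consist of all vertices outside $P_1\cupcup P_{i-1}$ with at least $r$ neighbours in $C_i$. Otherwise stop. By \ref{core}, $C_i\subseteq P_i$, so the process terminates. Let $U$ be the union of the sets $P_i$. Then $\phi(G\setminus U)<\phi(G)$. Moreover, $\chi(P_i)\le w\ell$ for each $i$; and if $i<j$, each vertex of $C_j$ has fewer than $r$ neighbours in $C_i$.

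\Claim{1}{For each vertex $v$, there are fewer than $s$ values of $i$ such that $v\notin C_i$ and $v$ has at least $R$ neighbours in $C_i$.}
Suppose that there are $s$ such values. We go through them in decreasing order, choosing a vertex $a_i\in C_i$ and a set $L_i\subseteq C_i$ of size $s$ for each. When we reach $i$, fewer than $s^2$ vertices have been chosen, all in later cores, so the set $F$ of their neighbours in $C_i$ has size at most $s^2r$. Since $R>kq+s^2r$, \ref{core} gives a neighbour $a_i\in C_i\setminus F$ of $v$ with at least $q$ neighbours in $C_i\cap M(v)$. At least $q-s^2r=r$ of these are outside $F$; let $L_i$ be a stable set of $s$ of them. The chosen vertices together with $v$ induce $H_s$, a contradiction. This proves (1).

\Claim{2}{Each vertex has neighbours in at most $p=3sr$ of the sets $C_i$.}
Suppose that $v$ does not satisfy this. By (1), there is a set $I$ of at least $2sr$ indices $i$ such that $v\notin C_i$, and $v$ has a neighbour $a_i\in C_i$ but has fewer than $R$ neighbours in $C_i$. Make a digraph on $I$, with an edge from $i$ to $j\ne i$ if $a_i$ has at least $R$ neighbours in $C_j$. By (1) its outdegrees are less than $s$, so it has a stable set of size $r$. By \ref{ramsey}, this includes a set $I'$ of size $s$ such that the vertices $a_i\;(i\in I')$ are pairwise nonadjacent.

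We choose sets $L_i\subseteq C_i$ of size $s$, for $i\in I'$ in decreasing order. The vertex $a_i$ has at least $m$ neighbours in $C_i$. Fewer than $sR$ of them are adjacent to $v$ or to some $a_j$ with $j\in I'\setminus\{i\}$, and at most $s^2r$ have a neighbour in a set $L_j$ already chosen. At least $R-s^2r\ge r$ remain; let $L_i$ be a stable set of $s$ of them. Again we obtain $H_s$ with root $v$, a contradiction. This proves (2).

\Claim{3}{Each vertex has neighbours in at most $p'=p+3(s+1)pr$ of the sets $P_i$.}
Given $v$, let $I$ be the set of $i$ such that $v$ has a neighbour in $P_i$ but none in $C_i$. For $i\in I$ we have $v\notin C_i$ by \ref{core}, and each neighbour of $v$ in $P_i$ has at least $r$ neighbours in $C_i$. By (2) and \ref{select}, with $Q_i=C_i$ and $z=v$, it follows that $|I|<3(s+1)pr$. Together with (2), this proves (3).

\Claim{4}{For each $h$, there are at most $p''=w(p'+3(s+1)p'r)$ values of $j\ne h$ such that some vertex of $P_h$ has at least $r$ neighbours in $P_j$.}
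For each such $j$, choose a corresponding vertex $a_j\in P_h$; it has a neighbour in $C_h$. Fix $z\in C_h$, and consider those $j$ for which $a_j$ is adjacent to $z$. By (3), $z$ has a neighbour in $P_j$ for at most $p'$ of them. By (3) and \ref{select}, with $Q_j=P_j$, there are fewer than $3(s+1)p'r$ others. Summing over $z$ proves (4).

\bigskip

By (4), the indices can be partitioned into $2p''+1$ classes, such that for distinct $h,j$ in one class, every vertex of $P_h$ has fewer than $r$ neighbours in $P_j$. Consider the union of the sets $P_i$ over one class. By (3), its edges that join different sets $P_i$ form a graph of maximum degree at most $p'r$, and its other edges form a $w\ell$-colourable graph. Combining colourings of these two graphs, and using separate colours for different classes, we obtain
$$\chi(U)\le (2p''+1)(p'r+1)w\ell.$$
Each of $r,w,p',p''$ is a polynomial in $k$ depending only on $s$. This proves \ref{templates}.~\bbox

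\noindent{\bf Proof of \ref{local}.}\ \
Applying \ref{templates} at most $w^2$ times, we can delete a set of chromatic number at most $w^2f(k)\ell$ and leave a graph $G'$ with $\phi(G')=0$. The vertex set of a $K_{2m+1,2m+1}$ subgraph has size $w$, and has weight at least $(2m+1)^2-m(4m+2)>0$. So $G'$ has no such subgraph, and \ref{biclique} gives
$$\chi(G)\le w^2f(k)\ell+(2m+1)^\gamma,$$
where $\gamma$ depends only on $s$. Since $k\ge 2$ and $\ell\ge 1$, this is at most $k^a\ell$ for some $a$ depending only on $s$. This proves \ref{local}.~\bbox

Applying \ref{local} to the subgraph $G[X]$ provided by \ref{localize}, with $\ell=k^{2s^2+3s+2}c$, we conclude:
\begin{thm}\label{radiustwo}
Every tree of radius at most two is good.
\end{thm}

\section{Brooms}

Fix $s\ge 1$. An {\em $s$-broom} in $G$ is an induced subgraph consisting of a path $x_1\LL x_i$, called its {\em handle}, and $s$ further vertices, each adjacent within the subgraph to $x_i$ alone. Its {\em tip} is $x_1$. We start with an argument from~\cite{poly8}.

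\begin{thm}\label{attach}
Let $G$ be $(k,c)$-tame, let $x_1\LL x_i$ be an induced path, and let $C$ be a connected $2s$-large set disjoint from it. Suppose that $x_i$ has a neighbour in $C$, and $x_1\LL x_{i-1}$ do not. Then there is an $s$-broom whose handle begins with $x_1\LL x_i$ and whose other vertices lie in $C$.
\end{thm}
\Proof
Since $\chi(C)>k^{2s}$, some $z\in C$ has at least $k^{2s}$ neighbours in $C$. Let $L$ be a stable set of $2s$ of them. Take a shortest path in $G[C\cup\{x_i\}]$ from $x_i$ to a vertex $y$ with a neighbour in $L\cup\{z\}$, and append it to $x_1\LL x_i$. The result is an induced path disjoint from $L\cup\{z\}$, and only its last vertex $y$ has a neighbour in that set. If $y$ has $s$ neighbours in $L$, we are done. Otherwise, choose $L'\subseteq L\cap M(y)$ of size $s$. If $y$ is adjacent to $z$, extend the path by $z$; if not, extend it by a neighbour of $y$ in $L$ and then by $z$. In either case, adding $L'$ gives the required $s$-broom. This proves \ref{attach}.~\bbox

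For the induction we need control over the tip. A family $\mathcal W$ of subsets of $X\subseteq V(G)$ {\em splits} $X$ if for every $n\ge 0$ and every $(n+2)$-large $B\subseteq X$, there exists $W\in\mathcal W$ such that $B\cap W\ne\emptyset$ and $B\setminus W$ is $n$-large. There are two examples.
\begin{itemize}
\item The family of all one-vertex subsets of $X$ splits $X$.
\item If $Y$ is disjoint from $X$, and $Y\cap N(x)$ is $0$-large for each $x\in X$, then $\{X\cap N(y):y\in Y\}$ splits $X$. Indeed, given $B$, choose $x\in B$ and a block $K\subseteq Y\cap N(x)$, and apply \ref{avoid} to $K$ and $B$.
\end{itemize}
(Paths rooted in a set that covers $X$ are also used by Oum~\cite{oum}.)

\begin{thm}\label{rooted}
Let $k>j\ge 1$ and $n_j=2s+2j^2+4j-4$. Let $G$ be $(k,c)$-tame, let $X$ be $n_j$-large, and let $\mathcal W$ split $X$. Then there exist $W\in \mathcal W$ and an $s$-broom in $G[X]$, such that its handle has at least $j$ vertices and its tip is its unique vertex in $W$.
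\end{thm}
\Proof
We use induction on $j$. If $j=1$, take a connected $(2s+2)$-large set $C\subseteq X$, and $W\in\mathcal W$ meeting $C$ with $C\setminus W$ $2s$-large. Some component of $G[C\setminus W]$ is $2s$-large. Since $C$ is connected, some $x_1\in C\cap W$ has a neighbour in this component, and the result follows from \ref{attach}.

Now let $j\ge 2$, and put $n=n_{j-1}$, so that $n\ge 2s$ and $n_j=n+4j+2$. Assume that there is no $s$-broom as in the theorem. For $W\in\mathcal W$, a {\em $W$-path} is an induced path $x_1\LL x_i$ of $G[X]$ whose unique vertex in $W$ is $x_1$. Given such a path, define $S_0=W$ and $U_0=X\setminus W$, and
$$S_h=U_{h-1}\cap N(x_h),\qquad U_h=U_{h-1}\cap M(x_h)\qquad (1\le h\le i).$$
For $0\le h\le i$, the sets $S_0\LL S_h,U_h$ partition $X$, and appending any vertex of $S_h$ to $x_1\LL x_h$ gives a $W$-path. Let $E_h$ be the set of $u\in U_h$ such that $S_h\cap N(u)$ is $0$-large.

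\Claim{1}{For every $W$-path $x_1\LL x_i$, the sets $E_0\LL E_i$ are $n$-small.}
Suppose that $E_h$ is $n$-large. The family $\{E_h\cap N(y):y\in S_h\}$ splits $E_h$. By the inductive hypothesis, there exist $y\in S_h$ and an $s$-broom in $G[E_h]$, with at least $j-1$ vertices in its handle, whose tip is the unique neighbour of $y$ in it. Since $E_h\subseteq U_h$, we can put $x_1\LL x_h,y$ in front of the handle, and obtain an $s$-broom as in the theorem. This contradiction proves (1).

\bigskip

Let $X_0=X$. For $g=1\LL j-1$ in turn, let $X_g$ be the subset of $X_{g-1}$ given by \ref{escape}, with $n+3g-2$ in place of $n$. Then $X_{j-1}$ is $(n+3j+3)$-large.

\Claim{2}{Let $0\le g\le j-1$ and $i=j-g$. For every $W$-path $x_1\LL x_i$ with $x_i\in X_g$, the set $S_i\cap X_g$ is $(n+3g)$-small.}
We use induction on $g$. If $g=0$ and $S_j$ is $n$-large, then by \ref{ramsey} it includes a stable set of size $s$, and this completes an $s$-broom as in the theorem. So let $g\ge 1$, and suppose that $S_i\cap X_g$ is $(n+3g)$-large. By the choice of $X_g$, the vertices $u\in S_i\cap X_g$ for which
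$$B_u=X_{g-1}\cap N(u)\cap M(x_i)$$
is $(n+3g-2)$-small form an $(n+3g-1)$-small set. By (1), and since $i+1\le k-1$, we can therefore choose $u\in S_i\cap X_g$ outside $E_0\cupcup E_{i-1}$, such that $B_u$ is $(n+3g-2)$-large.

For $0\le h<i$ we have $u\in U_h\setminus E_h$, and so $B_u\cap S_h$ is $0$-small. Also $B_u\cap S_i=\emptyset$. Hence $B_u\cap U_i$ is $(n+3g-3)$-large. But for the $W$-path $x_1\LL x_i,u$, this set is included in $S_{i+1}\cap X_{g-1}$, and $u\in X_{g-1}$. This contradicts the statement for $g-1$, and so proves (2).

\bigskip

We finish with the path argument of Gy\'arf\'as~\cite{perfect}. By (2), for every $W$-path $x_1\LL x_i$ in $G[X_{j-1}]$ with $i\le j$, the set $S_i\cap X_{j-1}$ is $(n+3j)$-small. Take a connected $(n+3j+3)$-large set $C\subseteq X_{j-1}$, and $W\in\mathcal W$ meeting $C$ such that $C\setminus W$ is $(n+3j+1)$-large. Let $C_1$ be the vertex set of a component of $G[C\setminus W]$ with maximum chromatic number, and choose $x_1\in C\cap W$ with a neighbour in $C_1$.

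Suppose that $i<j$, and we have a $W$-path $x_1\LL x_i$ in $G[X_{j-1}]$ and a connected set $C_i\subseteq U_{i-1}\cap X_{j-1}$ containing a neighbour of $x_i$, with
$$\chi(C_i)>(k-i+1)k^{n+3j}c.$$
This is so for $i=1$. Since $\chi(C_i\cap S_i)\le k^{n+3j}c$, some component of $G[C_i\setminus S_i]$ has chromatic number more than $(k-i)k^{n+3j}c$. Let $C_{i+1}$ be its vertex set. As $C_i$ is connected and meets $S_i$, some $x_{i+1}\in C_i\cap S_i$ has a neighbour in $C_{i+1}$, and the construction continues.

When $i=j$, the set $C_j\subseteq U_{j-1}$ is $2s$-large, and \ref{attach} gives an $s$-broom as in the theorem, a contradiction. This proves \ref{rooted}.~\bbox

For each broom $H$ there exist $j,s$ such that every $s$-broom with at least $j$ vertices in its handle contains $H$ as an induced subgraph. So \ref{rooted}, with $X=V(G)$ and the family of one-vertex sets, implies:
\begin{thm}\label{brooms}
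Every broom is good.
\end{thm}

\section{Completing the proof}

To handle disconnected forests, we adapt an argument of Chudnovsky, Scott and Seymour~\cite{pairs}, which was used for a similar purpose in~\cite{poly8}.
\begin{thm}\label{union}
The disjoint union of two good forests is good.
\end{thm}
\Proof
Let $H$ be the disjoint union of good forests $H_1,H_2$. Choose $n$ such that in every $(k,c)$-tame graph, each $n$-large set includes induced copies of both $H_1$ and $H_2$. Let $V(H_1)=\{h_1\LL h_p\}$, and let $h_0$ be a new vertex with no neighbours. Let $k\ge p+2$, and suppose that $G$ is $(k,c)$-tame and $H$-free, and $V(G)$ is $(n+2p+1)$-large.

For $i=0\LL p$ we will find vertices $v_1\LL v_i$ that induce a copy of $H_1[\{h_1\LL h_i\}]$, and $(n+2(p-i)+1)$-large sets $B_j$ for $j\in\{0,i+1\LL p\}$, with the following property. For $1\le g\le i$, we have $B_j\subseteq N(v_g)$ if $h_j,h_g$ are adjacent, and $B_j\subseteq M(v_g)$ otherwise. For $i=0$ we take every $B_j$ to be $V(G)$.

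Assume that this has been done for some $i<p$, and put $m=n+2(p-i)-1$, so that the sets $B_j$ are $(m+2)$-large. For $j\in\{0,i+2\LL p\}$ and $v\in B_{i+1}$, let $B_j(v)$ be $B_j\cap N(v)$ if $h_j,h_{i+1}$ are adjacent, and $B_j\cap M(v)$ otherwise. Let $F_j$ be the set of $v\in B_{i+1}$ such that $B_j(v)$ is $m$-small.

We claim that $F_j$ is $n$-small. If $h_j,h_{i+1}$ are nonadjacent, this follows from \ref{avoid}. If they are adjacent and $F_j$ is $n$-large, then $F_j$ includes an induced copy of $H_1$. For each vertex $v$ of this copy, $B_j\setminus M(v)$ is $(m+1)$-small. Deleting these $p$ sets from $B_j$ leaves an $(m+1)$-large set. This includes an induced copy of $H_2$, and so $G$ is not $H$-free, a contradiction.

There are at most $p$ sets $F_j$, so we can choose $v_{i+1}\in B_{i+1}$ in none of them, and replace each $B_j$ by $B_j(v_{i+1})$. When $i=p$, the set $B_0$ includes an induced copy of $H_2$, which together with $v_1\LL v_p$ induces $H$, a contradiction. This proves \ref{union}.~\bbox

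Finally we deduce \ref{main}, in the following form.
\begin{thm}\label{final}
Let $H$ be a forest in which every component is a broom or has radius at most two. There exists $a$ such that for all integers $d,t\ge 1$, every $H$-free graph $G$ with no $K_d(t)$ subgraph satisfies $\chi(G)\le t(dt)^{a\lceil\log d\rceil}$.
\end{thm}
\Proof
By \ref{radiustwo}, \ref{brooms} and \ref{union}, $H$ is good; let $a$ be as in the definition. We use induction on $d$. If $d=1$, then $G$ has fewer than $t$ vertices and the bound holds. For $d\ge 2$, put
$$d'=\lceil d/2\rceil,\qquad k=dt,\qquad c=t(dt)^{a(\lceil\log d\rceil-1)}.$$
Since $\lceil \log d'\rceil=\lceil\log d\rceil-1$, the inductive hypothesis shows that every $X\subseteq V(G)$ with $\chi(X)>c$ includes the vertex set $K$ of a $K_{d'}(t)$ subgraph. The common neighbours of $K$ cannot include another such subgraph, because $2d'\ge d$, and so they have chromatic number at most $c$. Thus $K$ is a block. Also $\omega(G)<dt=k$. Hence $G$ is $(k,c)$-tame, and
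$$\chi(G)\le k^ac=t(dt)^{a\lceil\log d\rceil}.$$
This proves \ref{final}, and so proves \ref{main} with $b=2a+1$.~\bbox

\end{document}
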